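\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\pa}{\partial}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rk}{rank}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\dist}{dist}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{ques}[thm]{Question}
\theoremstyle{definition}
\newtheorem{eg}[thm]{Example}
\newtheorem{rmk}[thm]{Remark}

\begin{document}

\title[Density of movable poles]{Density of movable poles for Schlesinger systems and Frobenius manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove an a priori estimate for the Schlesinger equations: up to conjugation, a solution is bounded by its exponents and the inverse distance to its nearest pole. The constant does not depend on the monodromy. The matrix size and the number of singular points are arbitrary, and so are two of the residues; the other residues have rank at most one modulo scalars. We deduce that the poles of the branches of such a solution are dense in the configuration space whenever its monodromy has an unbounded braid orbit. This covers all Garnier systems and all semisimple Frobenius manifolds, with no genericity assumption. In particular, the poles are dense for the Frobenius manifold of every isolated hypersurface singularity that is neither simple nor simple elliptic.
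\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Isomonodromic deformations arose at the beginning of the twentieth century, in the work of R.~Fuchs, Schlesinger and Garnier on linear equations with moving singular points. They later entered singularity theory and mirror symmetry through primitive forms \cite{SaK, SaM} and semisimple Frobenius manifolds \cite{D1, D2}. Their basic analytic feature is the Painlev\'e property, established by Miwa \cite{Mi} and Malgrange \cite{Ma}: away from the fixed singularities, a solution has nothing worse than poles. The poles occur where a Birkhoff factorization breaks down, and their position depends transcendentally on the monodromy. This paper is concerned with where they lie.

Let $X_n=\{u\in\C^n : u_i\neq u_j \text{ for } i\neq j\}$, with $n\geq2$. Consider the Fuchsian system
\begin{equation}\label{fuchs}
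\frac{d\Phi}{dx}=\sum_{i=1}^n\frac{R_i}{x-u_i}\,\Phi,\qquad R_i\in\End(\C^r),\qquad R_\infty:=-\sum_{i=1}^n R_i .
\end{equation}
Its monodromy is independent of $u$ if $R=(R_1,\dots,R_n)$ solves the \emph{Schlesinger equations}
\begin{equation}\label{schl}
\pa_kR_i=\frac{[R_k,R_i]}{u_k-u_i}\quad (i\neq k),\qquad
\pa_kR_k=-\sum_{i\neq k}\frac{[R_k,R_i]}{u_k-u_i},
\end{equation}
where $\pa_k=\pa/\pa u_k$. Every local solution extends meromorphically to the universal cover of $X_n$ \cite{Ma}. Each lift of a ball $B\subset X_n$ thus gives a \emph{branch} of the solution over $B$. We will use the following data.
\begin{itemize}
\item The \emph{exponents}, which are the eigenvalues of $R_1,\dots,R_n,R_\infty$. They are constant, and $\theta(R)$ denotes the largest of their absolute values.
\item The \emph{size} $|R|:=\inf_{g\in\GL_r}\max_i\|gR_ig^{-1}\|$, where $\|\cdot\|$ is the operator norm.
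\item The \emph{monodromy} $M_\gamma$ of \eqref{fuchs} along a loop $\gamma$. The monodromies of the branches over $B$ form one orbit of the pure braid group. We call this orbit \emph{unbounded} if, for some $\gamma$, the numbers $\tr M_\gamma$ are unbounded as the branch varies.
\end{itemize}

\begin{ques}\label{question}
Suppose that the monodromy of a solution has an unbounded orbit. Are the poles of its branches dense in $X_n$?
\end{ques}

The earlier results known to us are either local or concern the sixth Painlev\'e equation, which is the case $r=2$, $n=3$. The local behaviour at a movable singularity of a Garnier system was studied by Gontsov \cite{Go}. For Painlev\'e VI, Guzzetti \cite{Gu} described poles accumulating at a fixed singular point. Chen, Kuo and Lin \cite{CKL} studied the absence of poles for special parameters, where explicit formulas are available. Eremenko, Gabrielov and Hinkkanen \cite{EGH} classified the solutions $y(t)$ that avoid all four values $0,1,t,\infty$. The bounded orbits for this equation were described by Cantat and Loray \cite{CL}. The difficulty in Question \ref{question} is that a given ball is far from the diagonals, so the expansions at the fixed singularities say nothing about it. Moreover, the monodromy is prescribed and cannot be assumed generic.

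We answer Question \ref{question} affirmatively under the condition
\begin{equation}\label{star}
\text{for each } i<n, \text{ the matrix } R_i \text{ has an eigenvalue } c_i \text{ with } \rk(R_i-c_i)\leq1. \tag{$*$}
\end{equation}
Nothing is required of $R_n$ and $R_\infty$. Table \ref{table} lists some systems satisfying \eqref{star}.

\begin{table}[h]
\caption{\label{table}Systems satisfying \eqref{star}}
\begin{tabular}{|c|c|c|}
\hline
System & $r$ & $n$\\ \hline\hline
Painlev\'e VI, all parameters & $2$ & $3$\\ \hline
Garnier systems, all parameters & $2$ & any\\ \hline
Tsuda's systems \cite{T} & any & any\\ \hline
Semisimple Frobenius manifolds & $n$ & any\\ \hline
\end{tabular}
\end{table}

\subsection*{Poles of solutions with large monodromy}
The main step is an estimate in the spirit of Landau's theorem on functions that omit two values. It says that a solution cannot be large at a point unless it has a pole nearby.

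\begin{thm}\label{landau}
Let $K\subset X_n$ be compact. There is a constant $C=C(n,r,K)$ with the following property. If a solution $R$ of \eqref{schl} satisfies \eqref{star} and is holomorphic on a ball of centre $p$ and radius $d$ contained in $K$, then
\begin{equation}\label{landau-ineq}
|R(p)|\leq C\left(\theta(R)+\frac1d\right).
\end{equation}
\end{thm}

We argue by Zalcman's rescaling method \cite{Z}; rescaling has been applied to Painlev\'e transcendents by Steinmetz \cite{Stz}. If \eqref{landau-ineq} failed, we would obtain a solution of Garnier's autonomous limit \cite{Ga} of \eqref{schl} which has nilpotent residues and nonzero size, and whose invariants do not move. We rule this out by passing to the dual Lax matrix of \cite{AHH, Ha}. The relevant components of its spectral curve turn out to be rational, while the nilpotency makes the tautological differential on them holomorphic.

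Large monodromy forces $|R|$ to be large at every point. This leads to our main result. We write $2B$ for the ball with the same centre as $B$ and twice the radius.

\begin{thm}\label{main}
Fix a ball $B$ with $\overline{2B}\subset X_n$, a loop $\gamma$, a matrix size $r$ and a number $\theta_0$. There is a constant $C>1$ with the following property. Let $R$ be a meromorphic solution on $2B$ with polar set $\Theta$. Assume that $R$ satisfies \eqref{star}, that $\theta(R)\leq\theta_0$, and that $T:=|\tr M_\gamma|\geq C$. Then
\begin{equation}\label{main-ineq}
\sup_{u\in B}\dist(u,\Theta)\leq\frac{C}{\log T},\qquad
\operatorname{vol}_{2n-2}(\Theta)\geq \frac{(\log T)^2}{C}.
\end{equation}
In particular, the answer to Question \ref{question} is yes for every solution satisfying \eqref{star}.
\end{thm}

A semisimple Frobenius manifold is governed by a skew-symmetric matrix $V(u)$, a function of the canonical coordinates which is meromorphic on the universal cover of $X_n$. By the branches and the poles of the Frobenius manifold we mean those of $V$. The monodromy is encoded in a Stokes matrix $S$, and we can read off from $S$ that the orbit is unbounded.

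\begin{thm}\label{frobenius}
Consider a semisimple Frobenius manifold with Stokes matrix $S$.
\begin{enumerate}
\item Every point of $X_n$ is the centre of a ball $B$ for which the following holds with some $C>1$. If the Stokes matrix of a branch over $2B$ has an entry of absolute value $T\geq C$, then this branch has a pole within distance $C/\log T$ of every point of $B$.
\item The poles are dense in $X_n$, unless $S'+S'^{\,t}$ is real and positive semidefinite for every indecomposable block $S'$ of $S$ of size at least $3$.
\end{enumerate}
\end{thm}

\begin{cor}\label{examples}
The poles are dense for the following Frobenius manifolds:
\begin{enumerate}
\item the universal unfolding of an isolated hypersurface singularity which is neither simple nor simple elliptic, with any primitive form;
\item the even quantum cohomology of a smooth projective variety $Y$ with $c_1(Y)^2\neq0$ in $H^4(Y,\C)$, provided that it is convergent and generically semisimple.
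\end{enumerate}
\end{cor}

Part (2) applies, for instance, to $\mathbb{P}^m$ for all $m\geq2$. Without \eqref{star}, Theorem \ref{landau} is false (Example \ref{counter}), and we do not settle Question \ref{question} in that generality.

Section 2 contains the proof of Theorem \ref{landau}. Section 3 treats bounded braid orbits of Stokes matrices; it is linear algebra and does not use Section 2. In Section 4 we combine the two to prove the remaining statements, and then discuss the hypotheses.

\section{Analytic side: the Schlesinger equations}

\subsection{The frozen flows and their dual form}
Fix $u\in X_n$. For each $k$, the right-hand sides of \eqref{schl} define a quadratic vector field on the space of tuples $Q=(Q_1,\dots,Q_n)$. We call its local flow the \emph{$k$-th frozen flow at $u$}.

We recall the dual form of these flows \cite{AHH, Ha}. Let $W=W_1\oplus\dots\oplus W_n$ be a vector space with projections $E_i$, and put $U=\sum_iu_iE_i$. For $a\in\End(W)$ with blocks $a_{ij}:W_j\to W_i$, define
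\begin{equation}\label{gamma}
\Gamma_{ij}=\frac{a_{ij}}{u_j-u_i}\quad(i\neq j),\qquad \Gamma_{ii}=0,\qquad B_k=[\Gamma,E_k].
\end{equation}
Thus $(B_k)_{ij}=(\delta_{jk}-\delta_{ik})\Gamma_{ij}$. Since $[B_k,U]=[a,E_k]$, we have
\begin{equation}\label{lax}
[zE_k+B_k,\ zU+a]=[B_k,a],\qquad z\in\C.
\end{equation}
For distinct $i,j,k$ we also have
\begin{equation}\label{entry}
[B_k,a]_{ij}=\Gamma_{ik}a_{kj}+a_{ik}\Gamma_{kj}=(u_j-u_i)\Gamma_{ik}\Gamma_{kj}.
\end{equation}

Let $F:W\to\C^r$ and $G:\C^r\to W$ be linear maps with components $F_i$ and $G_i$. Put $a=-GF$ and $Q_i=F_iG_i$. Then
\begin{equation}\label{traces}
\tr(a_{i_1i_2}a_{i_2i_3}\cdots a_{i_mi_1})=(-1)^m\tr(Q_{i_1}\cdots Q_{i_m}).
\end{equation}

\begin{lem}\label{dual}
If $\dot F=-FB_k$ and $\dot G=B_kG$, then $\dot a=[B_k,a]$ and
$$\dot Q_i=\frac{[Q_k,Q_i]}{u_k-u_i}\quad(i\neq k),\qquad \dot Q_k=-\sum_{i\neq k}\frac{[Q_k,Q_i]}{u_k-u_i}.$$
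\end{lem}
\begin{proof}
The formula for $\dot a$ is immediate. For $i\neq k$,
$$\dot F_i=F_k\Gamma_{ki}=\frac{Q_kF_i}{u_k-u_i},\qquad \dot G_i=\Gamma_{ik}G_k=-\frac{G_iQ_k}{u_k-u_i},$$
which gives $\dot Q_i$. The last formula holds because $\sum_iQ_i=FG$ is constant.
\end{proof}

\subsection{Stationary points}
We view $W$ as a module over the free algebra generated by $a,E_1,\dots,E_n$. Its submodules are the $a$-invariant subspaces of the form $\bigoplus_iW_i'$ with $W_i'\subset W_i$.

\begin{lem}\label{simple}
Suppose that
\begin{enumerate}
\item $W$ is a simple module, and $\dim W_i\leq1$ for $i<n$;
\item $a$ and all the diagonal blocks $a_{ii}$ are nilpotent;
\item for each $k$ there is a block diagonal $D_k$ with $[B_k,a]=[D_k,a]$.
\end{enumerate}
Then $a=0$.
\end{lem}

\begin{proof}
Let $J=\{i<n:W_i\neq0\}$, and choose a generator $e_i$ of $W_i$ for each $i\in J$. If $J$ is empty, then $\ker a$ is a nonzero submodule, so $a=0$. Assume that $J$ is not empty. By \eqref{lax} and (3), each of the matrices $N_k(z)=zE_k+B_k-D_k$ commutes with $L(z)=zU+a$.

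\medskip
\noindent\emph{Step 1: for $k\in J$, the function $u_kz$ is an eigenvalue of $L(z)$, simple for large $z$.}

For large $z$, the matrix $U+a/z$ can be block diagonalized by a matrix which is holomorphic in $1/z$ and equals $1$ at $z=\infty$. The $i$-th block is $u_i+a_{ii}/z+O(z^{-2})$. As $a_{ii}$ is nilpotent, the eigenvalues of $L(z)$ coming from this block have the form
\begin{equation}\label{infinity}
y=u_iz+o(1),\qquad z\to\infty .
\end{equation}
The $k$-th block gives a single eigenvalue. It is simple, it is meromorphic in $1/z$, and its eigenline tends to $W_k$. Let $\Sigma$ be the compact connected Riemann surface of this algebraic function $y(z)$, and let $p\in\Sigma$ be the point defined by this germ at $z=\infty$. Then $1/z$ is a local coordinate at $p$, and $p$ is the only point over $z=\infty$ at which $y/z=u_k$.

The eigenvalue $y$ is simple at all but finitely many points of $\Sigma$. Hence $N_k$ acts on its eigenline by a meromorphic function $m$ on $\Sigma$. Being an eigenvalue of $N_k(z)$, the function $m$ has no pole over a finite value of $z$. For large $z$, the matrix $N_k=zE_k+O(1)$ has one simple eigenvalue $z+O(1)$, whose eigenline tends to $W_k$, and its other eigenvalues are bounded. At a pole of $m$, the eigenline of $y$ must therefore tend to $W_k$, so that $y/z\to u_k$. Thus $p$ is the only possible pole, and $m/z\to1$ there. So $m$ has exactly one pole, which is simple, and $\Sigma\cong\mathbb{P}^1$.

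Consider on $\Sigma$ the differential
$$\omega=z\,d(y/z)=dy-y\,\frac{dz}{z}.$$
It is holomorphic over $z\neq0,\infty$. Over $z=0$ the function $y$ vanishes, because $a$ is nilpotent, and $dz/z$ has only simple poles. So $\omega$ is holomorphic there. At a point over $z=\infty$, the function $\tilde y=y-u_iz$ vanishes for some $i$ by \eqref{infinity}, and $\omega=d\tilde y-\tilde y\,dz/z$ is again holomorphic. Since $\Sigma$ has genus zero, $\omega=0$. Hence $y=u_kz$.

\medskip
\noindent\emph{Step 2: there is $k\in J$ with $a_{ik}=0$ for all $i\in J$.}

For $k\in J$, let $\psi^k(z)$ be the eigenvector of $L(z)$ with eigenvalue $u_kz$ whose $W_k$-component is $e_k$. It is rational in $z$. Expanding the equation $L\psi^k=u_kz\psi^k$ at infinity gives
$$\psi^k=e_k+z^{-1}\Gamma e_k+O(z^{-2}).$$
Let $j\in J\setminus\{k\}$. Then $N_j\psi^k=m_j\psi^k$ for a rational function $m_j(z)$. It has no finite pole, so it is a polynomial. Taking $W_k$-components, we find
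$$m_j=-(D_j)_{kk}+z^{-1}\Gamma_{kj}\Gamma_{jk}+O(z^{-2}).$$
Therefore $a_{kj}a_{jk}=0$. Also $a_{kk}=0$ by (2). For distinct $i,j,k\in J$, condition (3) and \eqref{entry} show that $a_{ik}a_{kj}$ is a multiple of $a_{ij}$. So the relation on $J$ given by $i\prec j$ if $a_{ij}\neq0$ is a strict partial order. Take $k$ minimal.

\medskip
\noindent\emph{Step 3: conclusion.}

For this $k$ we have $N_k\psi^k=m\psi^k$ with $m$ nonconstant. Let $i\in J\setminus\{k\}$. Since $\Gamma_{ik}=0$, the $W_i$-component of this equation reads $(m+(D_k)_{ii})\psi^k_i=0$, and so $\psi^k_i=0$. Hence
$$\psi^k=e_k+\sum_{l\geq1}w_lz^{-l},\qquad w_l\in W_n .$$
The equation $a\psi^k=z(u_k-U)\psi^k$ now says that
$$ae_k=(u_k-u_n)w_1,\qquad aw_l=(u_k-u_n)w_{l+1}.$$
The span of the $w_l$ is thus a submodule which does not contain $e_k$, so it is zero. Then $ae_k=0$. By simplicity, $W=\C e_k$ and $a=0$.
\end{proof}

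\begin{prop}\label{liouville}
Let $Q_1,\dots,Q_n$ and $\sum_iQ_i$ be nilpotent, with $\rk Q_i\leq1$ for $i<n$. Suppose that every function $\tr(Q_{i_1}\cdots Q_{i_m})$ is constant on the trajectory through $Q$ of each frozen flow at $u$. Then $|Q|=0$.
\end{prop}

\begin{proof}
Write $Q_i=F_iG_i$, with $W_i=\C$ for $i<n$ and $W_n=\C^r$. Then $a=-GF$ and $a_{ii}=-G_iF_i$ are nilpotent, because $FG$ and $F_iG_i$ are. Choose a composition series of the module $W$. Its factors satisfy (1) and (2) of Lemma \ref{simple}. We claim that they also satisfy (3).

Fix $k$, and let $F(t)$, $G(t)$ and $a(t)$ evolve as in Lemma \ref{dual}. The vector field $a\mapsto[B_k,a]$ is tangent to the linear space of endomorphisms that preserve the chosen series. So $a(t)$ preserves the series, and the endomorphism $a'(t)$ induced on a factor $W'$ solves the same equation. By \eqref{traces} and the hypothesis, the traces of all words in $a(t),E_1,\dots,E_n$ are constant. These traces determine the composition factors of a module \cite{P}, so the composition factors of $(W,a(t))$ do not depend on $t$.

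Simplicity is an open condition. For small $t$, the module $(W',a'(t))$ is therefore isomorphic to one of finitely many simple modules. Its trace functions are continuous in $t$, hence constant. So $a'(t)$ stays in the orbit of $a'(0)$ under $\prod_i\GL(W_i')$. Its derivative at $t=0$ is tangent to this orbit, which is condition (3).

By Lemma \ref{simple}, $a$ acts by zero on every factor. Hence all the traces \eqref{traces} vanish. The non-unital algebra generated by the $Q_i$ then consists of nilpotent matrices, so the $Q_i$ are strictly triangular in a common basis. Conjugating by diagonal matrices in this basis gives $|Q|=0$.
\end{proof}

\subsection{Rescaling}
The function $Q\mapsto|Q|$ is invariant under conjugation and satisfies $|cQ|=|c|\,|Q|$. It is upper semicontinuous, being an infimum of continuous functions. Moreover,
\begin{equation}\label{trace-bound}
|\tr(Q_{i_1}\cdots Q_{i_m})|\leq r\,|Q|^m .
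\end{equation}

\begin{proof}[Proof of Theorem \ref{landau}]
Suppose that there is no such constant. Then for each positive integer $\nu$ there is a solution $R^\nu$ satisfying \eqref{star}, holomorphic on a ball in $K$ of centre $p_\nu$ and radius $d_\nu$, with
$$|R^\nu(p_\nu)|>\nu\big(\theta(R^\nu)+1/d_\nu\big).$$
On the closed ball $\|u-p_\nu\|\leq d_\nu/2$, the upper semicontinuous function
$$\big(d_\nu/2-\|u-p_\nu\|\big)\,|R^\nu(u)|$$
attains its maximum at some point $q_\nu$. Put $\rho_\nu=|R^\nu(q_\nu)|$ and $\epsilon_\nu=d_\nu/2-\|q_\nu-p_\nu\|$. Comparison with the value at $p_\nu$ gives
\begin{equation}\label{large}
\epsilon_\nu\rho_\nu>\nu/2,\qquad \rho_\nu>\nu\,\theta(R^\nu).
\end{equation}
In particular $\rho_\nu\to\infty$. By maximality, $|R^\nu(u)|\leq2\rho_\nu$ whenever $\|u-q_\nu\|\leq\epsilon_\nu/2$. After conjugating $R^\nu$ by a constant matrix, we may assume that $\|R_i^\nu(q_\nu)\|\leq2\rho_\nu$ for all $i$. Set
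$$Q^\nu(\xi)=\rho_\nu^{-1}R^\nu(q_\nu+\xi/\rho_\nu),\qquad \|\xi\|<\nu/4 .$$
Then $|Q^\nu(0)|=1$ and $|Q^\nu(\xi)|\leq2$. The derivatives $\pa Q^\nu/\pa\xi_k$ are given by the right-hand sides of \eqref{schl}, evaluated at $Q^\nu$ and at $u=q_\nu+\xi/\rho_\nu$.

Pass to a subsequence along which $q_\nu\to q\in K$ and $Q^\nu(0)\to Q$. Upper semicontinuity gives $|Q|\geq1$. By \eqref{large}, the exponents of $Q^\nu$ tend to zero. Hence all $Q_i$ and $\sum_iQ_i$ are nilpotent, and \eqref{star} gives $\rk Q_i\leq1$ for $i<n$.

Solutions of ordinary differential equations depend continuously on initial values and parameters. So near $\xi=0$, the restriction of $Q^\nu$ to the $k$-th coordinate axis converges to the trajectory through $Q$ of the $k$-th frozen flow at $q$. By \eqref{trace-bound}, the holomorphic function $\tr(Q^\nu_{i_1}\cdots Q^\nu_{i_m})$ is bounded by $2^mr$ on the ball of radius $\nu/4$. By Cauchy's inequalities, its first derivatives are $O(1/\nu)$ on the unit ball. Its limit is therefore constant on each of these trajectories. Proposition \ref{liouville} gives $|Q|=0$, a contradiction.
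\end{proof}

\section{Monodromy side: braid orbits of Stokes matrices}

\subsection{Triangular bases}
We review the braid group action on Stokes matrices \cite{D1}. Let $S$ be a unipotent upper triangular $n\times n$ matrix. On $\C^n$, put
$$\ell(x,y)=x^tSy,\qquad I(x,y)=\ell(x,y)+\ell(y,x).$$
A basis $v=(v_1,\dots,v_n)$ is \emph{triangular} if its Gram matrix $(s_{ij})=(\ell(v_i,v_j))$ is unipotent upper triangular. In that case $I(v_i,v_i)=2$, and $I(v_i,v_j)=s_{ij}$ for $i<j$. Let $r_i(x)=x-I(x,v_i)v_i$ be the reflection in $v_i$. The braid group $\mathrm{Br}_n$ acts on triangular bases by
$$\sigma_i:(v_i,v_{i+1})\longmapsto(r_iv_{i+1},\,v_i),$$
the other vectors being unchanged. The \emph{orbit of $S$} is the set of Gram matrices of the bases obtained in this way from the standard one. We will use three standard properties.
\begin{itemize}
\item[(a)] The move $\sigma_i$ carries $v_i$ one step to the right without changing it. So any subcollection of a basis can be moved, unchanged, to consecutive positions.
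\item[(b)] The move $\sigma_i^2$ applies $-r_ir_{i+1}$ to $v_i$ and $v_{i+1}$. On the plane they span, this map has determinant $1$ and trace $2-s_{i,i+1}^2$.
\item[(c)] The product $c=r_1\cdots r_n$ is invariant under $\mathrm{Br}_n$. The full twist, or its inverse, replaces each $v_j$ by $\pm cv_j$.
\end{itemize}

Join $i$ and $j$ by an edge when $I(v_i,v_j)\neq0$. The \emph{indecomposable blocks} of a Gram matrix are the principal submatrices given by the connected components of this graph. A partition of a basis into two $I$-orthogonal parts survives every move. So if $S$ is indecomposable, then so is every matrix in its orbit.

\subsection{Bounded orbits}

\begin{prop}\label{bounded}
Suppose that the orbit of $S$ is bounded. Then $S'+S'^{\,t}$ is real and positive semidefinite for every indecomposable block $S'$ of size at least $3$.
\end{prop}

Finite orbits were studied by Dubrovin and Mazzocco \cite{DM} for $n=3$ and by Stefanov \cite{Stf} in general; for bounded orbits with $n=3$, see \cite{CL}. We give a direct proof. Call $S$ \emph{elliptic} if all entries of all matrices in its orbit lie in the real interval $[-2,2]$. Limits of elliptic matrices are elliptic. By (a), so are their principal submatrices.

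\begin{lem}\label{elliptic}
If $S$ is elliptic, then $S+S^t$ is positive semidefinite.
\end{lem}

\begin{proof}
We work over $\R$. Let $S$ be a counterexample of minimal size $n$. Let $O$ be its orbit, and let $\overline O$ be the closure, which is compact and invariant. For every matrix in $\overline O$, the proper principal submatrices of $I$ are positive semidefinite.

The form $I$ of $S$ is nondegenerate. Indeed, if a vector in the radical had a nonzero $j$-th coordinate, then deleting $v_j$ would give a smaller counterexample. Since $I$ is semidefinite on a hyperplane, its signature is $(n-1,1)$. The determinant of $I$ is constant on $\overline O$, so the signature is $(n-1,1)$ throughout $\overline O$.

No matrix in $\overline O$ has an entry $\pm2$. Otherwise, by (a), we may assume that $s_{i,i+1}=\pm2$. Put $w=v_i\mp v_{i+1}$. Then $r_ir_{i+1}$ fixes $w$ and sends $v_i$ to $v_i+2w$. By (b) and boundedness, $I(w,v_j)=0$ for all $j$, contradicting nondegeneracy. Consequently $I$ is positive definite on the plane spanned by $v_i$ and $v_{i+1}$, and $\sigma_i^2$ acts on that plane by a rotation.

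We claim that the orders of these rotations are bounded on $O$. Let $I^*$ be the form dual to $I$, and let $\xi_1,\dots,\xi_n$ be the basis dual to $v$. The number $I^*(\xi_j,\xi_j)$ is a proper principal minor of $I$ divided by $\det I$. Hence
\begin{equation}\label{timelike}
I^*(\xi_j,\xi_j)\leq0
\end{equation}
for every basis in the orbit. The move $\sigma_i^2$ acts on the plane $\Pi$ spanned by $\xi_i$ and $\xi_{i+1}$ by the dual rotation. This is a rotation for a Euclidean structure that depends continuously on $s_{i,i+1}\in(-2,2)$. If the claim fails, then for some $i$ there is a convergent sequence in $O$ along which the order is infinite or tends to infinity. The lines spanned by the iterates of $\xi_i$ then become dense in $\Pi$. By \eqref{timelike}, the form $I^*$ of the limit matrix is nonpositive on $\Pi$. This is impossible for a plane in a space of signature $(n-1,1)$, and the claim follows.

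So some power $\sigma_i^N$, with $N>0$, fixes every basis in the orbit, and $s_{i,i+1}$ takes only finitely many values on $O$. By (a), the set $O$ is finite.

Each $r_j$ preserves the two halves of the cone $\{x:I(x,x)\leq0\}$. By the Perron--Frobenius theorem for cones, $c$ has an eigenvector $y$ with eigenvalue $\eta>0$. Since the $v_j$ are linearly independent, a vector fixed by $c$ is orthogonal to all of them. Hence $\eta\neq1$. The $\eta$-eigenspace is then totally isotropic, so it is the line $\R y$.

Let $h(v)$ be the logarithm of the Euclidean norm of the coordinate vector of $y$ in the basis $v$. For $b\in \mathrm{Br}_n$, the difference $h(bv)-h(v)$ depends only on $b$ and on the Gram matrix $S'$ of $v$. Indeed, $S'$ determines both the matrix of $c$ and the change of basis. Denote this difference by $\kappa(b,S')$. It satisfies $\kappa(bb',S')=\kappa(b,b'S')+\kappa(b',S')$, so
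$$\chi(b)=\sum_{S'\in O}\kappa(b,S')$$
defines a homomorphism $\mathrm{Br}_n\to\R$. It vanishes on each $\sigma_i^N$, hence identically. But by (c), its value on the full twist is $\pm(\#O)\log\eta\neq0$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{bounded}]
By (a), the orbit of each block is bounded. So we may assume that $S$ is indecomposable and that $n\geq3$. By Lemma \ref{elliptic}, it suffices to show that $S$ is elliptic. If it is not, then by (a) some basis in the orbit has $s_{i,i+1}\notin[-2,2]$. Let $P$ be the plane spanned by $v_i$ and $v_{i+1}$. By (b), the map $-r_ir_{i+1}|_P$ has no eigenvalue of absolute value $1$. By indecomposability, there is $j\neq i,i+1$ such that $I(v_j,\cdot)$ is nonzero on $P$. The values of this linear form on the pairs obtained from $(v_i,v_{i+1})$ by $\sigma_i^{2m}$, $m\in\Z$, are then unbounded. This is a contradiction.
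\end{proof}

\section{Density of movable poles}

\subsection{Poles of Schlesinger systems}

\begin{proof}[Proof of Theorem \ref{main}]
Since a ball is contractible, $\gamma$ defines a free homotopy class of loops in $\C\setminus\{u_1,\dots,u_n\}$ for every $u\in2B$. The number $\tr M_\gamma$ is constant on the connected set $2B\setminus\Theta$. By compactness there is $\Lambda$ such that, for each $u\in\overline B$, this class contains a loop with
$$\int\sum_{i=1}^n\frac{|dx|}{|x-u_i|}\leq\Lambda .$$
Apply Gronwall's inequality to \eqref{fuchs} along this loop, and take the infimum over all conjugates of $R(u)$. We obtain
$$T\leq r\exp\big(\Lambda|R(u)|\big),\qquad u\in B\setminus\Theta .$$
Let $d_0$ be the radius of $B$, and put $d=\min(d_0,\dist(u,\Theta))$. Theorem \ref{landau}, with $K=\overline{2B}$, gives a constant $C_1$ such that
$$\log T\leq\log r+\Lambda C_1\big(\theta_0+1/d\big).$$
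Put $\epsilon=2\Lambda C_1/\log T$. If $T$ exceeds a constant depending only on $B,\gamma,r,\theta_0$, then $d\leq\epsilon<d_0/2$. Hence $\dist(u,\Theta)\leq\epsilon$, which is the first inequality in \eqref{main-ineq}.

There are at least $c_1\epsilon^{-2n}$ disjoint balls of radius $2\epsilon$ with centres in $B$, where $c_1>0$ depends only on $B$. They lie in $2B$, and each of them contains a ball of radius $\epsilon$ centred on $\Theta$. The set $\Theta$ is an analytic hypersurface. By Lelong's inequality, its volume in such a ball is at least $\pi^{n-1}\epsilon^{2n-2}/(n-1)!$. Summing over the balls gives the second inequality.

Finally, all branches of a solution have the same exponents, and they all satisfy \eqref{star} if one does. If the orbit is unbounded, then for any ball $B$ as above there is a loop $\gamma$ for which $|\tr M_\gamma|$ is unbounded on the branches over $2B$. One of these branches therefore has a pole in $2B$. Since $B$ is arbitrary, the poles are dense.
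\end{proof}

\subsection{Poles of Frobenius manifolds}
We need the following facts from \cite[Lectures 3--5]{D2}. Near a semisimple point with distinct canonical coordinates, let $\Psi(u)$ be the transition matrix from a flat frame to the frame of normalized idempotents. Let $\mu$ be the grading operator. Then $V=\Psi\mu\Psi^{-1}$ is skew-symmetric, and
\begin{equation}\label{de}
\pa_k\Psi=B_k\Psi,\qquad \pa_kV=[B_k,V].
\end{equation}
Here $B_k$ is given by \eqref{gamma}, with $a=V$ and all $W_i=\C$. The matrix $V$ extends meromorphically to the universal cover of $X_n$; see also \cite{Ma}.

Choose $\varphi\in\R$ and a ball $B$ so small that the real parts of the numbers $e^{\sqrt{-1}\varphi}u_i$ are distinct on $\overline{2B}$. For each branch of $V$ over $2B$, the equation $dY/dz=(U+V/z)Y$ has a Stokes matrix $(s_{ij})$, which is independent of $u$. Up to changes of sign of the basis vectors, these matrices form an orbit of the pure braid group, for the action of Section 3.

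Consider also the Fuchsian system
\begin{equation}\label{second}
(U-x)\frac{d\Phi}{dx}=\Big(V+\frac12\Big)\Phi .
\end{equation}
Let $M_i$ be its monodromies along the standard loops determined by $\varphi$. If $S+S^t$ is invertible, the $M_i$ are the reflections in a basis with Gram matrix $S+S^t$; see \cite[Lecture 5]{D2} and \cite{BJL}. Hence
\begin{equation}\label{trace-stokes}
\tr(M_iM_j)=n-4+s_{ij}^2,\qquad i<j .
\end{equation}
For fixed $u$, both sides are entire functions of the skew-symmetric matrix $V$, and $S+S^t$ is invertible when $V$ is small. So \eqref{trace-stokes} holds for every $V$.

\begin{proof}[Proof of Theorem \ref{frobenius}]
Given a branch of $V$, let $\Psi$ be a local invertible solution of \eqref{de}. Put $F=-\Psi^{-1}$ and $G=(V+\frac12)\Psi$. Then $-GF=V+\frac12$, $\pa_kF=-FB_k$ and $\pa_kG=B_kG$. By the computation in Lemma \ref{dual}, the matrices
$$R_i=-\Psi^{-1}E_i\Big(V+\frac12\Big)\Psi$$
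solve \eqref{schl}. They have rank one, so \eqref{star} holds. The exponents are $0$, $-\frac12$ and the eigenvalues of $\mu+\frac12$, which are the same for all branches. The system \eqref{fuchs} is conjugate to \eqref{second}. Wherever $V$ is holomorphic, $\Psi$ continues as a holomorphic invertible matrix, so every pole of $R$ is a pole of $V$. Part (1) now follows from \eqref{trace-stokes} and Theorem \ref{main}, applied to the finitely many loops that occur in \eqref{trace-stokes}.

Suppose that the poles are not dense. Choose $B$ so that no branch has a pole in $2B$. By (1), the orbit of $S$ under the pure braid group is bounded. This subgroup has finite index in $\mathrm{Br}_n$, which acts by polynomial maps, so the whole orbit is bounded. Proposition \ref{bounded} gives (2).
\end{proof}

\begin{proof}[Proof of Corollary \ref{examples}]
(1) For any primitive form, the Stokes matrices are those of the Lefschetz thimbles of a morsification. They are the integer matrices given by the Seifert form in distinguished bases; see \cite[Section 8]{He} and \cite[Section 2.5]{HR}. Ebeling \cite{E} proved that there are infinitely many such matrices unless the singularity is simple or simple elliptic. So the orbit is unbounded, and Theorem \ref{frobenius}(1) applies.

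(2) Up to inversion, $S^{-1}S^t$ is conjugate to the monodromy at $z=0$, which is $(-1)^{\dim Y}\exp(2\pi\sqrt{-1}\,c_1(Y)\cup)$ \cite{D2}. Since $c_1(Y)^2\neq0$, it has a Jordan block of size at least $3$. The same is then true of $c'=-S'^{-1}S'^{\,t}$ for some indecomposable block $S'$, necessarily of size at least $3$. Suppose that $I'=S'+S'^{\,t}$ is real and positive semidefinite. The map $c'=1-S'^{-1}I'$ fixes the radical of $I'$ pointwise. On the quotient by the radical it is orthogonal for a definite form, hence diagonalizable. Its Jordan blocks therefore have size at most $2$, a contradiction. So Theorem \ref{frobenius}(2) applies.
\end{proof}

\subsection{The hypotheses and the remaining cases}

\begin{rmk}
The term $1/d$ in \eqref{landau-ineq} has the right order. After a constant conjugation we may assume that $\|R_i(p)\|\leq|R(p)|+1$. Since \eqref{schl} is quadratic, the local existence theorem shows that $R$ is holomorphic within distance $c_2/(|R(p)|+1)$ of $p$, with $c_2>0$ uniform for $p\in K$. So near a pole, $|R|$ is comparable to the inverse distance to the polar set, with constants that do not depend on the monodromy.
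\end{rmk}

\begin{rmk}
Some hypothesis on the orbit is needed for poles to exist. For a simple singularity the Frobenius structure is polynomial, and the critical values define a covering of the configuration space \cite{Lo}. Hence no branch has a pole. We make no assertion about solutions with bounded orbit.
\end{rmk}

Finally, the number of unrestricted residues in Theorem \ref{landau} cannot be raised from two to three.

\begin{eg}\label{counter}
Take $n=2$, $r=3$, $\lambda\in\C$ and
$$A_1=\lambda\begin{pmatrix}0&1&0\\0&0&1\\0&0&0\end{pmatrix},\qquad
A_2=\lambda\begin{pmatrix}0&0&0\\1&0&0\\0&-1&0\end{pmatrix},\qquad Z=A_1+A_2 .$$
These three matrices are nilpotent. The functions $R_i=(u_1-u_2)^ZA_i(u_1-u_2)^{-Z}$ solve \eqref{schl}, have no poles, and satisfy $\theta(R)=0$. On the other hand $\tr\big((R_1R_2)^2\big)=2\lambda^4$. By \eqref{trace-bound}, $|R|\to\infty$ as $\lambda\to\infty$, so \eqref{landau-ineq} fails. The orbit of each of these solutions is a single point, so the example does not decide Question \ref{question} for general residues.
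\end{eg}

\end{document}
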